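\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\alb}{\operatorname{alb}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\BB}{\mathcal B}
\newcommand{\Ord}{\mathcal R}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gb}{\mathfrak b}
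\newcommand{\gc}{\mathfrak c}
\newcommand{\ot}{\otimes}

\title[Pluricanonical maps and local systems of rank two]{On the pluricanonical maps of varieties carrying local systems of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Generic vanishing and the Fourier--Mukai transform make the local systems of rank one on a variety into a tool of birational geometry, and the estimates they produce often do not involve the dimension. Hacon and Pardini \cite{HP}, for instance, proved that a generically finite morphism onto a variety of general type and maximal Albanese dimension is birational as soon as the second plurigenera agree. Further work in this direction (\cite{CH}, \cite{JLT}) led to the following

\medskip
\noindent{\bf Theorem.} {\em If $X$ is of general type and of maximal Albanese dimension, then $|3K_X|$ is birational.}
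\medskip

When the Albanese fibers are curves, $|4K_X|$ is birational \cite{JS}. Koll\'ar \cite{Ko} studied what remains of this picture when $H_1(X,\ZZ)$ is replaced by a non-abelian quotient of $\pi_1(X)$, and the Albanese map by the corresponding Shafarevich map. There generic vanishing is not available, and his bound for birationality is exponential in $\dim(X)$.

Here we show that the independence of the dimension survives the passage from rank one to rank two. For a smooth projective variety $X$, let $d(X)$ be the least integer $d$ with the following property: there are finitely many representations
$$\rho_1,\dots,\rho_s\colon \pi_1(X)\to \GL_2(\CC)$$
such that every subvariety through a very general point of $X$, on a desingularization of which all the $\rho_i$ have finite image, has dimension $\le d$. Thus $d(X)$ is the fiber dimension of the Shafarevich map defined by the local systems of rank two. Characters alone would give the fiber dimension of the Albanese map, so $d(X)\le \dim(X)-\dim\alb_X(X)$.

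Let $r_d$ be the least positive integer such that $|mK|$ is birational for all $m\ge r_d$ on all smooth projective varieties of general type of dimension $\le d$. It exists by \cite{HM1}, \cite{Ta}, \cite{Ts}, and $r_0=1$.

\medskip
\noindent{\bf Theorem 1.} {\em There is an absolute constant $C$ with the following property. If $X$ is any smooth projective variety of general type and $d=d(X)$, then $|mK_X|$ is birational for every
$$m\ge C(d+1)r_d .$$}

The bound depends neither on $\dim(X)$ nor on the number $s$ of representations, so the rank of $\bigoplus\rho_i$ is arbitrary. The $\rho_i$ need not be semisimple and their images may have torsion. Since $d(X)\le\dim(X)$, the bound is optimal up to the factor $C(d+1)$. The case $d=0$ reads as follows.

\medskip
\noindent{\bf Corollary 2.} {\em If $X$ is of general type and $\pi_1(X)$ has a generically large representation in $\GL_2(\CC)^s$ for some $s$, then $|mK_X|$ is birational for every $m\ge C$.}
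\medskip

This applies, for example, to every variety of general type that maps generically finitely to a product of an abelian variety and of any number of Hilbert modular or quaternionic Shimura varieties of neat level. Many such varieties have no irregular \'etale cover at all.

We also obtain a birationality criterion in the spirit of \cite[Theorem 3]{HP}, with no hypothesis on the target.

\medskip
\noindent{\bf Corollary 3.} {\em Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties of the same dimension, with $X$ of general type, and let $d=d(X)$. If $P_m(X)=P_m(Y)$ for one $m\ge C(d+1)r_d$, then $f$ is birational.}
\medskip

By the work of Corlette and Simpson \cite{CS}, the non-abelian local systems of rank two come from orbifold curves and from arithmetic quotients of polydiscs. The main point of the proof of Theorem 1 is that maps to these spaces satisfy two uniform positivity estimates. The terminology is explained in \S\ref{modular}.

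\medskip
\noindent{\bf Theorem 4.} {\em There is an absolute constant $c>0$ with the following property. Let $X$ be of general type, let $f\colon X\to S=\Lambda\backslash\HH^k$ be a modular map whose image $Y$ has dimension $n$, and let $\lambda$ be $\frac1k$ times the orbifold canonical class of $S$. Then:
\begin{itemize}
\item[a)] the Seshadri constant of $\lambda|_Y$ at a very general point is $\ge c$;
\item[b)] $K_X-nf^*\lambda$ is pseudoeffective.
\end{itemize}
In particular, if $f$ is generically finite, then $\vol(K_X)\ge (cn)^n$.}
\medskip

Part a) rests on Breuillard's height gap theorem \cite{Br}. The idea of deriving from that theorem a Margulis lemma that is uniform in the field of definition is due to Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. Estimates of Seshadri constants by the area of curves in an embedded ball go back, for locally symmetric varieties, to Hwang and To \cite{HT}. What we add is that an arbitrary subvariety with dense monodromy meets the thick part. Part b) rests on the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}. We prove it for several maps at once, and this is why the number of representations does not affect the bound. The abelian directions are treated with the covering trick of \cite{Ko}, \cite{Pa}.

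We do not settle the question for arbitrary generically large fundamental groups: the rank is used in an essential way in Theorem \ref{CS} and in Lemma \ref{margulis}. The constants $c$ and $C$ are explicit in terms of Breuillard's constant, and we have not tried to optimize them.

\medskip
\noindent{\bf Notation and conventions.}
Varieties are complex and irreducible. A linear system is {\em birational} if it defines a map that is birational onto its image, and $P_m(X)=h^0(mK_X)$. A property holds at a {\em very general} point if it holds outside a countable union of proper closed subsets. An {\em abelian cover} is a connected finite \'etale Galois cover with abelian group. We write $\equiv$ for numerical equivalence, $\tilde X$ for the universal cover of $X$ and $\gm_x$ for the ideal of a point. The upper half plane $\HH$ carries the metric of curvature $-1$, with distance $\dist$.

\section{Preliminaries}
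This section collects the results that we quote, and reduces the study of representations of rank two to that of certain holomorphic maps.

\subsection{Modular maps}\label{modular}
By a {\em polydisc quotient} we mean a quotient $q\colon\HH^k\to S=\Lambda\backslash\HH^k$ of one of the following two kinds.
\begin{itemize}
\item[i)] {\em Fuchsian}: $k=1$ and $\Lambda\subset\PSL_2(\RR)$ is discrete and cocompact.
\item[ii)] {\em Arithmetic}: $\KK$ is a totally real number field, $\BB$ is a quaternion algebra over $\KK$ split at exactly $k\ge1$ real places, $\Ord\subset\BB$ is an order, and $\Lambda\subset\PSL_2(\RR)^k$ is the image of the group $\Ord^1$ of elements of reduced norm $1$.
\end{itemize}
The space $S$ is a normal quasi-projective variety, and the canonical bundle of $\HH^k$ descends to an ample $\QQ$-line bundle on $S$ (\cite{BB}). We denote by $\lambda$ this class {\em divided by $k$}.

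A {\em modular map} of a smooth projective variety $X$ consists of a homomorphism $\pi_1(X)\to\Lambda$, whose image is Zariski dense in $\PSL_2(\CC)^k$, and of an equivariant holomorphic map
$$\tilde f=(\tilde f_1,\dots,\tilde f_k)\colon\tilde X\to\HH^k.$$
It induces a morphism $f\colon X\to S$. The pull-back of the cotangent bundle of $\HH$ by $\tilde f_v$ descends to a line bundle $L_v$ on $X$, and the differential of $\tilde f_v$ descends to a map $\omega_v\colon L_v\to\Omega^1_X$. We have
\begin{equation}\label{lambda}
f^*\lambda\equiv\frac1k(L_1+\dots+L_k).
\end{equation}
Modular maps pull back to \'etale covers and to smooth modifications of $X$.

The Zariski closure of $\tilde f(\tilde X)$ in $(\PP^1)^k$ is invariant under $\PSL_2(\CC)^k$, hence
\begin{equation}\label{dense}
\tilde f(\tilde X)\ \text{ is Zariski dense in }(\PP^1)^k .
\end{equation}
In particular $\tilde f(\tilde X)$ is not contained in the fixed locus of any $1\neq\gamma\in\Lambda$. So, for general $x\in X$, the points of $\HH^k$ over $f(x)$ have trivial stabilizer, and $q$ is a local isomorphism there.

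\subsection{Representations of rank two}
A representation of $\pi_1(X)$ in $\PSL_2(\CC)$ {\em comes from an orbicurve} if it factors through the homomorphism of fundamental groups induced by an orbifold morphism from $X$ to a compact orbifold curve.

\begin{thm}\label{CS}
Let $X$ be a smooth projective variety.
\begin{itemize}
\item[a)] Let $\sigma\colon\pi_1(X)\to\SL_2(\CC)$ have Zariski dense image. Then either its projectivization comes from an orbicurve, or $\sigma$ is conjugate to a representation over a number field, its traces are algebraic integers, and each of its Galois conjugates underlies a polarized complex variation of Hodge structure.
\item[b)] A representation of $\pi_1(X)$ whose image is Zariski dense in a Borel subgroup of $\PSL_2(\CC)$ comes from an orbicurve.
\end{itemize}
\end{thm}
\begin{proof}
Statement a) is the main theorem of \cite{CS}. Statement b) is the description of $H^1(X,\chi)$ for characters $\chi$ of infinite order, which goes back to Beauville, Simpson and Arapura; for this form of it see \cite{ACM}, \cite{LPT}.
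\end{proof}

\begin{prop}\label{reduction}
Let $X$ be a smooth projective variety. There exist abelian covers $X_2\to X_1$, $X_1\to X$ and modular maps $f_1,\dots,f_t$ of $X_2$ such that the general fiber of $(f_1,\dots,f_t,\alb_{X_2})$ has dimension $\le d(X)$.
\end{prop}
\begin{proof}
Let $\rho_1,\dots,\rho_s$ be as in the definition of $d(X)$. Let $\bar\rho_i$ be the projectivization of $\rho_i$, and $G_i\subset\PSL_2(\CC)$ the Zariski closure of its image. If $\dim G_i=1$, then $G_i^0$ is abelian and $G_i/G_i^0$ is cyclic. If $\dim G_i=2$, then $G_i$ is a Borel subgroup.

\medskip
\noindent{\bf Step 1.} {\em Construction of the covers.}

Let $N>0$ be divisible by the order of the torsion subgroup of $H_1(X,\ZZ)$ and by the orders of the cyclic groups just mentioned. Let $X_1\to X$ be the cover with group $H_1(X,\ZZ)/N$. If $\dim G_i=1$, then $\bar\rho_i$ is abelian on $\pi_1(X_1)$. The restriction of $\det\rho_i$ to $\pi_1(X_1)$ factors through the free abelian group $NH_1(X,\ZZ)$, so it has a square root. Hence $\bar\rho_i$ lifts to $\sigma_i\colon\pi_1(X_1)\to\SL_2(\CC)$.

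Let $X_2\to X_1$ correspond to the subgroup generated by the squares. Suppose that $\dim G_i=3$ and put $\Gamma:=\sigma_i(\pi_1(X_2))$. The trace field of $\Gamma$ is the invariant trace field of $\sigma_i(\pi_1(X_1))$, which is a commensurability invariant. Therefore (\cite[\S 3.3, \S 3.5]{MR})
\begin{equation}\label{field}
\KK:=\QQ(\tr\gamma:\gamma\in\Gamma)=\QQ((\tr\gamma)^2:\gamma\in\Gamma).
\end{equation}

\noindent{\bf Step 2.} {\em If $\dim G_i\ge2$, then on $\pi_1(X_2)$ the representation $\bar\rho_i$ factors through the monodromy of a modular map of $X_2$.}

Suppose first that it comes from an orbicurve. Its image is not virtually abelian, so the orbicurve is $\Lambda\backslash\HH$ for a cocompact Fuchsian group $\Lambda$, and the image of $\pi_1(X_2)$ in $\Lambda$ is Zariski dense. This gives a modular map.

Otherwise $\dim G_i=3$ and the second alternative of Theorem \ref{CS}, a) holds. Then $\BB:=\KK[\Gamma]$ is a quaternion algebra over the number field $\KK$, and $\Ord:=\OO_\KK[\Gamma]$ is an order (\cite[\S3.2]{MR}). An irreducible polarized variation of rank two and trivial determinant has monodromy conjugate into either $\mathrm{SU}(2)$ or $\SL_2(\RR)$. In the latter case its period map is an equivariant holomorphic map to $\HH$. So $\KK$ is totally real and $\BB$ splits exactly at the places of the second kind. Their number $k$ is positive because $\Gamma$ is infinite, and the period maps give an equivariant map $\tilde X_2\to\HH^k$.

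The Zariski closure of $\Gamma$ in $\PSL_2(\CC)^k$ surjects onto each factor. If it were a proper subgroup, then by Goursat's lemma two of the projections would be conjugate. Two distinct embeddings of $\KK$ would then agree on all $(\tr\gamma)^2$, against \eqref{field}.

\medskip
\noindent{\bf Step 3.} {\em The fibers.}

Let $f_1,\dots,f_t$ be the maps of Step 2. Let $V$ be a desingularization of the component through a very general point of a fiber of $(f_1,\dots,f_t,\alb_{X_2})$. The image of $H_1(V,\ZZ)$ in $H_1(X_2,\ZZ)$ is finite, so every abelian representation of $\pi_1(X_2)$ has finite image on $\pi_1(V)$. This applies to all $\det\rho_i$, and to $\bar\rho_i$ when $\dim G_i=1$. Since each $f_j$ is constant on $V$, the image of $\pi_1(V)$ in the corresponding group $\Lambda$ fixes a point of the polydisc and is finite. Hence every $\rho_i$ has finite image on $\pi_1(V)$. The same then holds on a desingularization of the image of $V$ in $X$, and so $\dim(V)\le d(X)$.
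\end{proof}

\subsection{Heights and functional transcendence}
Let $\LL$ be a number field and $\Sigma\subset\SL_2(\LL)$ a finite set. One defines
$$h(\Sigma)=\frac1{[\LL:\QQ]}\sum_w n_w\log^+\max_{\gamma\in\Sigma}\|\gamma\|_w,\qquad \hat h(\Sigma)=\lim_{p\to\infty}\frac{h(\Sigma^p)}p .$$
Here $w$ runs over the places of $\LL$, $n_w$ is the local degree, $\|\cdot\|_w$ is the standard operator norm and $\Sigma^p$ is the set of products of $p$ elements of $\Sigma$.

\begin{thm}\label{gap}{\em (Breuillard)}
There is an absolute constant $\epsilon_0>0$ such that $\hat h(\Sigma)\ge\epsilon_0$ whenever $\Sigma$ generates a Zariski dense subgroup of $\SL_2(\CC)$.
\end{thm}
\begin{proof}
Such a group is non-amenable and acts strongly irreducibly on $\CC^2$, so the main theorem of \cite{Br} applies.
\end{proof}

An arithmetic polydisc quotient is a connected Shimura variety whose adjoint group is $\QQ$-simple.

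\begin{thm}\label{AS}{\em (Mok--Pila--Tsimerman)}
Let $q\colon\HH^k\to S$ be an arithmetic polydisc quotient and $W\subset\HH^k\times S$ an algebraic subvariety. Let $U$ be an irreducible component of the intersection of $W$ with the graph of $q$. If $\dim(U)>\dim(W)-k$, then the image of $U$ in $S$ lies in a proper weakly special subvariety.
\end{thm}
\begin{proof}
This is \cite[Theorem 1.1]{MPT}.
\end{proof}

Because the adjoint group is $\QQ$-simple, a proper weakly special subvariety of $S$ of positive dimension is contained in a proper special subvariety. There are countably many of the latter, and the preimage of each of them in $\HH^k$ lies in a countable union of proper algebraic subvarieties of $(\PP^1)^k$. So \eqref{dense} implies that, if $f\colon X\to S$ is a modular map and $x\in X$ is very general, then {\em no proper weakly special subvariety of positive dimension passes through $f(x)$}.

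\subsection{Positivity}
If $L$ is an ample $\QQ$-line bundle on a projective variety $Y$ and $y$ is a smooth point, the Seshadri constant $\varepsilon(L;y)$ is the infimum of $(L\cdot T)/\mult_yT$ over the curves $T\subset Y$ through $y$.

\begin{lem}\label{sesh}
\begin{itemize}
\item[a)] If $\varepsilon(L;y)\ge c$ for one smooth point $y$, then the same holds at a very general point, and $L^{\dim(Y)}\ge c^{\dim(Y)}$.
\item[b)] If $\varepsilon(L;y)>1$, then $\OO_Y(uL)\ot\gm_y^u$ is globally generated for all sufficiently large and divisible $u$.
\end{itemize}
\end{lem}
\begin{proof}
See \cite[\S5.1]{La} for a) and \cite[\S5.4]{La} for b).
\end{proof}

\begin{thm}\label{CP}{\em (Campana--P\u{a}un \cite{CP})}
If $X$ is smooth and projective and $K_X$ is pseudoeffective, then every torsion free quotient of $\Omega^1_X$ has pseudoeffective determinant.
\end{thm}

\subsection{Abelian covers}
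The next lemma lets us pass to an abelian cover at a cost that does not depend on its degree.

\begin{lem}\label{descent}
Let $X'\to X$ be an abelian cover of smooth projective varieties of general type, and let $m_1\ge2$. If $|mK_{X'}|$ is birational for all $m\ge m_1$, then $|mK_X|$ is birational for all $m\ge4m_1$.
\end{lem}
\begin{proof}
Let $P$ be a torsion line bundle on $X$ and $m\ge2$. A section of $mK_X+P$ has a power that is a pluricanonical form, so it vanishes along the asymptotic multiplier ideal $\JJ:=\JJ(\|(m-1)K_X\|)\supset\JJ(\|mK_X\|)$. By \cite[Theorem 11.2.12]{La},
$$h^0(mK_X+P)=\chi(\OO_X(mK_X+P)\ot\JJ),$$
and this number does not depend on $P$. Hence the eigenspaces of the Galois group $G$ on $H^0(mK_{X'})$ all have dimension $P_m(X)$. In particular $P_m(X)>0$ for $m\ge m_1$, and it is enough to prove that $|3m_1K_X|$ is birational.

For each character $\chi$ of $G$ choose $t_\chi\neq0$ in the $\chi$-eigenspace $V_\chi$ of $H^0(m_1K_{X'})$, and put $u_\chi:=t_\chi/t_1$. Let $\mathcal K\subset\CC(X)$ be the field generated by the ratios of sections of $3m_1K_X$. For $s\in V_\chi$, the functions
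$$\frac{s}{t_\chi}=\frac{s\,t_{\chi^{-1}}t_1}{t_\chi t_{\chi^{-1}}t_1},\qquad
\frac{u_\chi u_\psi}{u_{\chi\psi}}=\frac{t_\chi t_\psi t_{(\chi\psi)^{-1}}}{t_{\chi\psi}t_{(\chi\psi)^{-1}}t_1}$$
belong to $\mathcal K$. So $\bigoplus_\chi\mathcal Ku_\chi$ is a subring of $\CC(X')$ of finite dimension over $\mathcal K$, hence a field, and it contains all the ratios $s/t_1$. It is therefore equal to $\CC(X')$. Taking invariants gives $\mathcal K=\CC(X)$.
\end{proof}

\section{Seshadri constants on polydisc quotients}
In this section we prove Theorem 4, a). Let $S=\Lambda\backslash\HH^k$ be arithmetic. We regard $\Lambda$ as a subgroup of $\PSL_2(\CC)$, acting on $\PP^1$, through the first factor. For $z,z'\in\HH^k$ we set
$$D(z,z'):=\frac1k\sum_{v=1}^k\dist(z_v,z'_v),$$
and we denote by $\Lambda_z(r)$ the subgroup generated by the $\gamma\in\Lambda$ with $D(z,\gamma z)<r$. A {\em pair} is a set of two distinct points of $\PP^1$. Put
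$$\delta:=\min\{\epsilon_0/7,\ 1/2\}.$$
The following is a form of the arithmetic Margulis lemma of \cite{FHR}. We include a proof of the precise statement that we need.

\begin{lem}\label{margulis}
Let $r\le\delta$ and assume that $\Delta:=\Lambda_z(r)$ has more than $60$ elements. Then one of the following holds:
\begin{itemize}
\item[a)] the nontrivial elements of $\Delta$ are parabolic and have the same fixed point;
\item[b)] $\Delta$ has no parabolic element and preserves exactly one pair.
\end{itemize}
\end{lem}
\begin{proof}
Call a subgroup of $\PSL_2(\CC)$ {\em elementary} if it fixes a point, preserves a pair, or has order $\le60$. By the classification of the algebraic subgroups of $\PSL_2(\CC)$, a non-elementary subgroup is Zariski dense.

\medskip
\noindent{\bf Step 1.} {\em Any generating set of a non-elementary group contains a subset of at most $14$ elements that generates a non-elementary group.}

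A nontrivial element has at most two fixed points, so we can find at most $3$ generators without a common fixed point. An element of order $>2$ preserves at most one pair, and a Klein four-group preserves three. Hence a group of order $>2$ preserves at most three pairs, and we can find at most $2+3$ generators that preserve no common pair. Finally, adjoining a new element to a finite group at least doubles its order, so at most $6$ generators suffice to generate a group of order $>60$. We take the union of these three sets.

\medskip
\noindent{\bf Step 2.} {\em $\Delta$ is elementary.}

Otherwise, by Step 1, there is a set $\Sigma\subset\Ord^1$ of at most $14$ elements, all with $D(z,\gamma z)<\delta$, that generates a Zariski dense group. Embed $\BB$ in $M_2(\LL)$ for a finite extension $\LL$ of $\KK$. The finite places, and the places over the real places where $\BB$ is ramified, contribute to $h(\Sigma^p)$ an amount that is bounded independently of $p$. If $w$ lies over the $v$-th split real place, then
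$$\log\|\gamma\|_w\le\tfrac12\dist(z_v,\gamma z_v)+O(1)\qquad\text{for all }\gamma\in\Ord^1 .$$
By the triangle inequality, and since $k\le[\KK:\QQ]$, we get
$$\hat h(\Sigma)\le\frac1{2[\KK:\QQ]}\sum_{v=1}^k\max_{\gamma\in\Sigma}\dist(z_v,\gamma z_v)\le\frac12\sum_{\gamma\in\Sigma}D(z,\gamma z)<7\delta\le\epsilon_0 .$$
This contradicts Theorem \ref{gap}.

\medskip
\noindent{\bf Step 3.} {\em If $\Delta$ contains a parabolic element, then a) holds.}

In this case $\BB$ has a nonzero nilpotent element, so $\BB=M_2(\KK)$ and $k=[\KK:\QQ]$. By Step 2, $\Delta$ fixes the fixed point of the parabolic element, which is $\KK$-rational. So the elements of $\Delta$ have eigenvalues in $\KK$.

Let $\gamma$ satisfy $D(z,\gamma z)<r$, and suppose that $(\tr\gamma)^2\ne4$. Then $\gamma$ is hyperbolic at every place $v$, with translation length $\ell_v\le\dist(z_v,\gamma z_v)$. The norm of the algebraic integer $(\tr\gamma)^2-4$ is $\prod_v4\sinh^2(\ell_v/2)$. As $\log\sinh$ is concave and increasing, we obtain
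$$1\le\prod_{v=1}^k2\sinh(\ell_v/2)\le(2\sinh(\delta/2))^k<1,$$
which is absurd. So all the generators of $\Delta$ are unipotent, and a) follows.

\medskip
\noindent{\bf Step 4.} {\em If $\Delta$ contains no parabolic element, then b) holds.}

If $\Delta$ fixes a point, its commutators are unipotent and therefore trivial. It then preserves the fixed pair of any of its nontrivial elements. So, by Step 2, $\Delta$ preserves a pair in any case. The subgroup fixing both points of this pair embeds in $\CC^*$ and has more than $30$ elements. It contains an element of order $>2$, so the pair is unique.
\end{proof}

We can now show that the image of a modular map always meets the thick part of $S$.

\begin{prop}\label{thick}
Let $f\colon X\to S$ be a modular map to an arithmetic polydisc quotient. There is a point $z_0\in\tilde f(\tilde X)$ such that $\Lambda_{z_0}(\delta/2)$ has order $\le60$.
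\end{prop}
\begin{proof}
For a group $\Delta$ as in Lemma \ref{margulis}, let $\Pi(\Delta)\subset\PP^1$ be the fixed point in case a) and the invariant pair in case b). If $\Delta\subset\Delta'$ are two such groups, then they fall under the same case and $\Pi(\Delta)=\Pi(\Delta')$.

Assume that the statement is false. Then $\Pi(z):=\Pi(\Lambda_z(\delta/2))$ is defined for every $z\in\tilde f(\tilde X)$. If $z,z'$ are two such points and $D(z,z')<\delta/4$, then both $\Lambda_z(\delta/2)$ and $\Lambda_{z'}(\delta/2)$ are contained in $\Lambda_{z'}(\delta)$, so $\Pi(z)=\Pi(z')$. Since $\tilde f(\tilde X)$ is connected, $\Pi(z)$ is constant on it. On the other hand $\Pi(\gamma z)=\gamma\Pi(z)$. So the image of $\pi_1(X)$ preserves a set of one or two points of $\PP^1$, contradicting its Zariski density.
\end{proof}

\begin{thm}\label{seshadri}
Let $f\colon X\to S$ be a modular map and $Y:=f(X)$. Then for very general $y\in Y$
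$$\varepsilon(\lambda|_Y;y)\ge c:=\delta^2/7680 .$$
\end{thm}
\begin{proof}
In the Fuchsian case $Y=S$ is a curve, and the orbifold canonical class has degree $\ge1/42>c$. So assume that $S$ is arithmetic.

Give $\HH^k$ the K\"ahler metric whose tensor is $\frac1k$ times the sum of the metric tensors of the factors. It is complete and has nonpositive sectional curvature. Its distance function is $\ge D$ by the Cauchy--Schwarz inequality, and its K\"ahler form is $2\pi$ times the Chern form of $\lambda$.

Let $z_0$ be as in Proposition \ref{thick}. Choose $z\in\tilde f(\tilde X)$ with trivial stabilizer, such that $D(z,z_0)<\delta/8$ and $y:=q(z)$ is a smooth point of $Y$. Let $\mathbf B$ be the geodesic ball of center $z$ and radius $\delta/8$. If $\gamma\mathbf B\cap\mathbf B\ne\emptyset$, then $D(z,\gamma z)<\delta/4$, and so $\gamma\in\Lambda_{z_0}(\delta/2)$. Thus $q$ is at most $60$ to one on $\mathbf B$.

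Let $T\subset Y$ be a curve through $y$. Then $q^{-1}(T)$ is a closed analytic curve in $\HH^k$ with multiplicity $\mult_yT$ at $z$. Analytic curves are stationary for the area, so the monotonicity formula in nonpositive curvature (\cite{An}; cf.\ also \cite{HT}) gives
$$\operatorname{area}(q^{-1}(T)\cap\mathbf B)\ge\pi(\delta/8)^2\mult_yT .$$
The map $q$ is unramified over the general point of $T$, so $2\pi(\lambda\cdot T)$ is the area of $T$. It follows that
$$\lambda\cdot T\ge\frac1{2\pi}\cdot\frac{\pi\delta^2}{60\cdot64}\mult_yT=c\,\mult_yT .$$
We conclude by Lemma \ref{sesh}, a).
\end{proof}

\section{The canonical class}
The class $\lambda$ is an average over all the places. To compare it with $K_X$ we need to know that {\em every} set of the forms $\omega_v$ is as independent as the dimensions allow.

\begin{prop}\label{transverse}
Let $f\colon X\to S$ be a modular map and let $g$ be a morphism from $X$ to a projective variety. Put $\nu:=\dim(g,f)(X)-\dim g(X)$. For every subset $I\subset\{1,\dots,k\}$ with $\nu$ elements, the forms $\omega_v$, $v\in I$, are linearly independent on $\ker dg_x$ for general $x\in X$.
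\end{prop}
\begin{proof}
This is clear if $\nu=0$ or $k=1$, so we assume that $S$ is arithmetic and $\nu\ge1$. If the statement fails, then the forms are dependent on $\ker dg$ at every point where $g$ has maximal rank.

Let $x$ be very general and let $F$ be the component through $x$ of the fiber of $g$. Near $x$ the variety $F$ is smooth and $f|_F$ has rank $\nu$, so $V:=f(F)$ has dimension $\nu$. A local branch of $\tilde f$ maps a neighborhood of $x$ in $F$ onto a submanifold $M\subset\HH^k$ of dimension $\nu$, with $q(M)\subset V$. Let $z\in M$ be the image of $x$.

By assumption the projection $p_I\colon\HH^k\to\HH^I$ has rank $<\nu$ everywhere on $M$. Hence the fiber of $p_I|_M$ through $z$ has positive dimension at $z$. The algebraic subvariety
$$W:=p_I^{-1}(p_I(z))\times V\subset\HH^k\times S$$
has dimension $(k-\nu)+\nu=k$, and we have just seen that its intersection with the graph of $q$ has a component of positive dimension through $(z,f(x))$. By Theorem \ref{AS}, a proper weakly special subvariety of positive dimension passes through $f(x)$. As observed after that theorem, this is impossible for $x$ very general.
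\end{proof}

\begin{thm}\label{canonical}
Let $X$ be a smooth projective variety with $K_X$ pseudoeffective, and let $f_j\colon X\to S_j$, $1\le j\le t$, be modular maps, with classes $\lambda_j$. Put $g_j:=(f_1,\dots,f_j)$, let $g_0$ be constant, and set $n_j:=\dim g_j(X)-\dim g_{j-1}(X)$. Then
$$K_X-\sum_{j=1}^tn_jf_j^*\lambda_j$$
is pseudoeffective.
\end{thm}
\begin{proof}
Let $k_j:=\dim(S_j)$, and let $\omega_{j,v}\colon L_{j,v}\to\Omega^1_X$ be the forms attached to $f_j$. For each $j$ choose a subset $I_j\subset\{1,\dots,k_j\}$ with $n_j$ elements. At a general point the forms $\omega_{j,v}$, $v\in I_j$, vanish on $\ker dg_j$, and by Proposition \ref{transverse} they are independent on $\ker dg_{j-1}$. Therefore the map
$$\bigoplus_{j=1}^t\bigoplus_{v\in I_j}L_{j,v}\longrightarrow\Omega^1_X$$
is injective. Theorem \ref{CP}, applied to the quotient of $\Omega^1_X$ by the saturation of the image, shows that $K_X-\sum_j\sum_{v\in I_j}L_{j,v}$ is pseudoeffective. Now average over all the choices of $I_1,\dots,I_t$. Each $L_{j,v}$ occurs with frequency $n_j/k_j$, so the claim follows from \eqref{lambda}.
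\end{proof}

\begin{proof}[Proof of Theorem 4]
Parts a) and b) are Theorem \ref{seshadri} and the case $t=1$ of Theorem \ref{canonical}. If $f$ is generically finite, then by b), a) and Lemma \ref{sesh} we have $\vol(K_X)\ge n^n(f^*\lambda)^n\ge(cn)^n$.
\end{proof}

\section{Pluricanonical maps}
We now prove Theorem 1. Each modular map supplies some of the local coordinates at a very general point, at a cost bounded by Theorem \ref{seshadri}. Theorem \ref{canonical} says that a fixed multiple of the canonical class pays for all these maps together. Fix an integer $b>1/c$.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of general type, let $d:=d(X)$ and put
$$m_1:=2b+2+2(d+1)(r_d+1).$$
Then $|mK_X|$ is birational for every $m\ge64m_1$.
\end{thm}
Since $m_1\le(2b+6)(d+1)r_d$, this gives Theorem 1 with $C=128(b+3)$.

\begin{proof}
Write $n:=\dim(X)$ and $r:=r_d$. We proceed in several steps.

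\medskip
\noindent{\bf Step 1.} {\em Passage to a cover.}

Let $X_2\to X_1\to X$ and $f_1,\dots,f_t$ be as in Proposition \ref{reduction}. Let $H$ be a very ample divisor on $A:=\Alb(X_2)$, and choose $N$ so large that $K_{X_2}-\frac{2n}{N^2}\alb_{X_2}^*H$ is big. Let $X_3\to X_2$ be the abelian cover obtained by pulling back the multiplication by $N$ on $A$, and let $a\colon X_3\to A$ be the induced map. The pull-back of $\alb_{X_2}^*H$ to $X_3$ is numerically equivalent to $N^2a^*H$, so $K_{X_3}-2na^*H$ is big.

Let $\bar Z$ be the canonical model of $X_3$ (\cite{BCHM}), and let $Z$ be a smooth modification of $X_3$ with a morphism $\mu\colon Z\to\bar Z$. By Lemma \ref{descent}, applied three times, it is enough to prove that $|mK_Z|$ is birational for all $m\ge m_1$. We write
$$K_Z=P+R,\qquad P:=\mu^*K_{\bar Z},$$
where $K_{\bar Z}$ is ample and $R$ is effective and $\mu$-exceptional.

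We regard $f_1,\dots,f_t$ and $f_{t+1}:=a$ as maps defined on $Z$. For $1\le j\le t+1$ we put
$$Y_j:=f_j(Z),\quad g_j:=(f_1,\dots,f_j),\quad n_j:=\dim g_j(Z)-\dim g_{j-1}(Z).$$
The general fiber of $g:=g_{t+1}$ has dimension $e=n-\sum_{j\le t+1}n_j$, and $e\le d$.

A rational curve in $Z$ lifts to the universal cover, so it is contracted by $g$. The fibers of $\mu$ are rationally chain connected (\cite{HM2}). Hence $g=\bar g\circ\mu$ for a morphism $\bar g$ defined on $\bar Z$.

Finally, consider the nef $\QQ$-divisor
$$B:=2b\sum_{j=1}^tn_jf_j^*\lambda_j+2na^*H .$$
By Theorem \ref{canonical} and the choice of $N$, the divisor $(2b+1)K_Z-B$ is the sum of a pseudoeffective divisor and a big one. So we can write
\begin{equation}\label{decomp}
(2b+1)K_Z\equiv B+A_0+E,
\end{equation}
where $A_0$ is an ample $\QQ$-divisor and $E$ is an effective $\QQ$-divisor.

\medskip
\noindent{\bf Step 2.} {\em Assume that $e>0$. If $x\in\bar Z$ is general and $\bar F_x$ is the fiber of $\bar g$ through $x$, then $\varepsilon(K_{\bar Z}|_{\bar F_x};x)\ge1/r$.}

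The fiber $\bar F_x$ is a disjoint union of normal varieties, and $\mu$ is an isomorphism over $x$. Let $F\subset Z$ be the component through $x$ of the fiber of $g$. It is smooth, of general type and of dimension $e\le d$, so $|rK_F|$ is birational. These maps vary algebraically with the fiber. So, for $x$ in a dense open subset of $Z\setminus R$, the system $|rK_F|$ defines an embedding in a neighborhood of $x$.

Given a curve $T\subset F$ through $x$, choose $G\in|rK_F|$ that passes through $x$ and does not contain $T$. We have $K_F=P|_F+R|_F$, and $R|_F$ is exceptional for $\mu|_F$ because the fiber is general. By the negativity lemma $G-rR|_F$ is effective. It coincides with $G$ near $x$, so
$$r(P\cdot T)=(G-rR|_F)\cdot T\ge\mult_xT .$$

\medskip
Let $U\subset Z$ be the set of the points $x\notin E\cup R$ such that:
\begin{itemize}
\item[--] $\mu$ is an isomorphism near $x$, and $x$ is general in the sense of Step 2;
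\item[--] all the maps $g_j$ have maximal rank at $x$;
\item[--] for $j\le t$, $f_j(x)$ is a smooth point of $Y_j$ and $\varepsilon(\lambda_j|_{Y_j};f_j(x))\ge c$.
\end{itemize}
By Theorem \ref{seshadri}, a very general point of $Z$ belongs to $U$. It is therefore enough to show that $|mK_Z|$ separates any two distinct points $x,x'\in U$. We fix two such points.

\medskip
\noindent{\bf Step 3.} {\em Construction of two ideals $\gb$ and $\gc$.}

For $1\le j\le t+1$, let $\gb_j\subset\OO_Z$ be the inverse image of the ideal of the reduced set $\{f_j(x),f_j(x')\}\subset Y_j$, which consists of one or two points. Put
$$\gb:=\prod_{j=1}^{t+1}\gb_j^{n_j}.$$
Let $u$ be a sufficiently large and divisible integer. Since $bc>1$, Lemma \ref{sesh}, b) shows that $\OO_Z(2ubf_j^*\lambda_j)\ot\gb_j^u$ is globally generated for $j\le t$. The sheaf $\OO_Z(2a^*H)\ot\gb_{t+1}$ is also globally generated, and $n_{t+1}\le n$. Hence
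\begin{equation}\label{ggb}
\OO_Z(uB)\ot\gb^u\quad\text{is globally generated.}
\end{equation}

Next let $\mathcal I$ be the ideal of $\bar F_x$ in $\bar Z$, and put $\gc_x:=\mathcal I+\gm_x^u$. This ideal is cosupported at $x$. Twist the exact sequence
$$0\to\mathcal I\to\gc_x\to\gm_x^u\OO_{\bar F_x}\to0$$
by $u(r+1)K_{\bar Z}$. By Serre's theorem the first term becomes globally generated and has no $H^1$. The last term becomes globally generated by Step 2 and Lemma \ref{sesh}, b); this is trivial if $e=0$. So the middle term becomes globally generated too. The same applies to $x'$. Setting $\gc:=\gc_x\gc_{x'}\OO_Z$, we find that
\begin{equation}\label{ggc}
\OO_Z(2u(r+1)P)\ot\gc\quad\text{is globally generated.}
\end{equation}

Now let $m\ge m_1$. Put $l:=m-2b-2$ and $\eta:=1/(un)$, and consider the multiplier ideal
$$\JJ:=\JJ\big((Z,E+lR);\ \gb^{1-\eta}\cdot\gc^{(e+1)/u}\big).$$

\medskip
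\noindent{\bf Step 4.} {\em The points $x$ and $x'$ are isolated points of the zero locus of $\JJ$.}

By symmetry it suffices to consider $x$. Near $x$ the divisor $E+lR$ is zero and $\gb_j=\gm_{f_j(x)}\OO_Z$. For each $j$ choose $n_j$ elements of $\gb_j$ whose differentials give a basis of the dual of $\ker dg_{j-1}/\ker dg_j$ at $x$. Altogether we get functions $z_1,\dots,z_{n-e}$ that generate the ideal of the fiber of $g$ near $x$. Complete them to local coordinates with functions $w_1,\dots,w_e$. Then, near $x$,
$$z_1\cdots z_{n-e}\in\gb\subset(z_1,\dots,z_{n-e})^{n-e},\qquad \gc=(z_1,\dots,z_{n-e})+(w_1,\dots,w_e)^u .$$

In a punctured neighborhood of $x$ the ideal $\gc$ is trivial and $\gb$ contains the equation of a reduced normal crossings divisor. Since $1-\eta<1$, the ideal $\JJ$ is trivial there.

Consider now the monomial valuation that has weight $u$ on the $z_i$ and weight $1$ on the $w_i$. It is centered at $x$, and its log discrepancy is $u(n-e)+e$. Its value on $\gb^{1-\eta}\cdot\gc^{(e+1)/u}$ is at least
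$$(1-\eta)u(n-e)+e+1\ \ge\ u(n-e)+e .$$
Therefore $\JJ\subset\gm_x$.

\medskip
\noindent{\bf Step 5.} {\em The system $|mK_Z|$ separates $x$ and $x'$.}

We have $l\ge2(e+1)(r+1)$ and $m-1=(2b+1)+l$. By \eqref{decomp}, the $\QQ$-divisor
\begin{multline*}
(m-1)K_Z-(E+lR)-(1-\eta)B-2(e+1)(r+1)P\\
\equiv A_0+\eta B+\big(l-2(e+1)(r+1)\big)P
\end{multline*}
is ample. In view of \eqref{ggb} and \eqref{ggc}, Nadel's vanishing theorem (\cite[\S9.4]{La}) gives $H^1(Z,\OO_Z(mK_Z)\ot\JJ)=0$. So the map
$$H^0(Z,\OO_Z(mK_Z))\to H^0(Z,\OO_Z(mK_Z)\ot\OO_Z/\JJ)$$
is surjective. By Step 4, there is a section of $mK_Z$ with arbitrarily prescribed values at $x$ and $x'$.
\end{proof}

\begin{proof}[Proof of Corollaries 2 and 3]
The hypothesis of Corollary 2 means that $d(X)=0$, and $r_0=1$. In the situation of Corollary 3, the injection $f^*\colon H^0(mK_Y)\to H^0(mK_X)$ is bijective, so the $m$-canonical map of $X$ factors through $f$. This map is birational by Theorem 1, hence so is $f$.
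\end{proof}

\end{document}
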